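\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\renewcommand\>{\rangle}
\newcommand\<{\langle}
\newcommand\EE{\mathbb{E}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\MM{\mathcal{M}}
\newcommand\LL{\mathcal{L}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}
\newcommand\bP{\mathbf{P}}
\newcommand\bQ{\mathbf{Q}}
\newcommand\dd{\mathbf{d}}
\newcommand\ve{\varepsilon}
\DeclareMathOperator\CAT{CAT}
\DeclareMathOperator\Lip{Lip}
\DeclareMathOperator\vol{vol}

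\begin{document}

\title[Central limit theorems for random walks on singular spaces]%
{Central limit theorems for random walks\\on singular spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Random walks with small isotropic geodesic steps are shown to converge
to Brownian motion on any locally compact, geodesically complete
$\CAT(\kappa)$ space of finite dimension, subject to a volume growth
bound that prevents explosion.  No stratification, decomposition into
flat pieces, or Poincar\'e inequality is assumed.  The limit does not
depend on the step distribution.  For unimodal steps, convergence
holds from every point of the top-dimensional part of the space,
however singular.  The limit is described in three ways.
Analytically, it is the diffusion of the Cheeger energy.
Infinitesimally, it is Gaussian: at each starting point its rescaled
law converges in total variation to a canonical Gaussian measure on
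the tangent cone.  Geometrically, it is a martingale.  Consequences
include the sharp Euclidean upper bound for the heat kernel in
nonpositive curvature and Weyl's law for compact spaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Overview}

In a vector space the central limit theorem (CLT) can be read as a
statement about averages or as a statement about random walks.  In a
curved space these readings separate.  The first concerns Fr\'echet
means, and Mattingly, Miller, and Tran \cite{MMT23} treat it on
smoothly stratified spaces with curvature bounded above.  The second
asks whether a walk with many small isotropic steps approaches
Brownian motion.  On Riemannian manifolds this goes back to
J{\o}rgensen \cite{Jor75} and Pinsky \cite{Pin76}.  On singular spaces
the available results concern cell complexes: Enriquez and Kifer
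\cite{EnK01} prove convergence on metric graphs, Brin and Kifer
\cite{BK01} construct Brownian motion on Euclidean complexes, Bouziane
\cite{Bou05} treats piecewise smooth complexes, and Nye \cite{Nye20}
proves convergence on cubical complexes for walks that start away from
the singularities.

This paper proves the random walk CLT, in its functional form, on
spaces that come with no cells or strata at all.  The geometric
hypotheses are an upper curvature bound and extendability of
geodesics.  The results
\begin{itemize}
\item
construct Brownian motion from every point in the support of the
volume measure, singular points included;
\item
show that it is the universal scaling limit of geodesic random walks;
\item
identify the Gaussian measure that a singular point sees; and
\item
show that Brownian motion is a martingale and bound its heat kernel.
\end{itemize}

\subsection*{Motivations}

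The introduction of \cite{MMT23} asks whether Gaussian objects on
singular spaces can be understood through random walks, heat
dissipation, or infinite divisibility.  It calls for a theory of
Brownian motion that goes beyond spaces assembled from flat pieces,
and it raises the martingale property of the resulting processes.
Theorems~\ref{t:invariance}--\ref{t:martingale} address these
questions.  They matter in statistics because heat kernels serve as
normal distributions on singular sample spaces and are simulated by
random walks \cite{Nye20,WN25}.

Analysis under an upper curvature bound lacks the usual tools.  Under
a lower bound, a Poincar\'e inequality leads to a continuous heat
kernel \cite{KMS01}.  Under an upper bound, the Cheeger energy
\cite{Che99} is still a quadratic form \cite{DGPS21}, and Sobolev
functions have been studied recently \cite{CCI26}.  But the Poincar\'e
inequality can fail, and the heat kernel can be discontinuous
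(Example~\ref{e:wedge}).  The general theory of Dirichlet forms
supplies a diffusion only outside a set of capacity zero, so it says
nothing about starting at a singularity of codimension two or more.
Those are the points of greatest interest in geometric statistics.

\subsection*{Methods}

The geometric input is the structure theory of Lytchak and Nagano
\cite{LN19}.  Three further ingredients carry the proofs.

\begin{enumerate}
\item
\emph{Reversibility.}  Choosing uniformly among the branches of a
geodesic yields a time-reversible step.  For complexes this rule and
its invariance are due to Ballmann and Brin \cite{BB95}.  The version
needed here is proved in Section~\ref{s:steps} as a preliminary.  The
proof exchanges the endpoints of a geodesic, an idea used by
Kapovitch, Lytchak, and Petrunin \cite{KLP21}, and it adapts
topological arguments of P.~Thurston \cite{Thu96} and of Kleiner and
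Kramer \cite{Kra11}.

\item
\emph{Overlap.}  Outside a closed set of codimension two, steps taken
from nearby points overlap by a definite amount.  This substitutes for
the missing Poincar\'e inequality and identifies the energy of the
limit with the Cheeger energy.

\item
\emph{Gaussian domination.}  The logarithm map nearly contracts
distances, so the density of the walk is dominated, step by step, by
that of a Euclidean walk.  At small times the dominating density has
total mass close to~$1$, which forces the inequality to be nearly an
equality.  This determines how the walk leaves a singular point
without any continuity of the heat kernel.  It is a discrete relative
of the comparison theorems in \cite{DGM76,CLY84}.
\end{enumerate}

\subsection*{Outline}

Section~\ref{s:core} states the main results, and
Section~\ref{s:prereqs} collects prerequisites.
Sections~\ref{s:steps} and~\ref{s:energy} treat reversibility and
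overlap.  Section~\ref{s:diffuse} proves convergence from initial laws
with densities, and Section~\ref{s:domination} treats Gaussian
domination.  The main theorems are assembled in Section~\ref{s:CLT}.

\section{Core ideas}\label{s:core}

\subsection{Linear and smooth settings}

Let $V_1,V_2,\dots$ be independent copies of a rotation-invariant
vector in~$\RR^n$ with identity covariance.  Donsker's theorem says
that $\sqrt h\,(V_1+\dots+V_{\lfloor t/h\rfloor})$ converges to
Brownian motion as $h\to0$.  The limit at time~$t$ has density
$$
  G_t(v) = (2\pi t)^{-n/2}e^{-|v|^2/2t}.
$$
On a Riemannian manifold, adding a vector is replaced by following the
geodesic with that initial velocity.  The proof of convergence expands
a smooth test function to second order along each step.

\subsection{Singular setting}

On a singular space there are no smooth test functions, and an initial
velocity need not determine a geodesic.  In this paper a
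\emph{geodesic} is a locally shortest path.

\begin{defn}\label{d:space}
Throughout, $(\MM,\dd)$ is a complete, locally compact, geodesic
$\CAT(\kappa)$ space of finite dimension $n\geq2$ in which every
geodesic extends to a geodesic defined on~$\RR$.  Its \emph{volume}
is the Hausdorff measure $\vol=\cH^n$, whose support is the
\emph{top-dimensional part}~$\MM^n$.  The volume is assumed to satisfy
\begin{equation}\label{eq:growth}
  \log\vol B(o,r)=o(r^2) \quad\text{as } r\to\infty
\end{equation}
for some point $o\in\MM$.
\end{defn}

Every compact geodesic space of finite dimension $n\geq2$ with
extendable geodesics and curvature locally bounded above qualifies,
after increasing~$\kappa$.  So do open books and phylogenetic tree
spaces \cite{BHV01}.  Condition~\eqref{eq:growth} serves only to
exclude explosion, which occurs even on some Hadamard manifolds.

A point is \emph{regular} if its tangent cone is~$\RR^n$.  It is a
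\emph{seam point} of \emph{valence} $k\geq3$ if its tangent cone is an
open book with $k$ pages: the product of the \emph{spine}~$\RR^{n-1}$
with $k$ rays joined at their endpoints.  Almost every geodesic
branches only at seam points, where it has $k-1$ continuations
(Proposition~\ref{p:generic}).

\begin{defn}[Walks]\label{d:walk}
Fix a random \emph{step length} $\ell\geq0$ with $\EE\ell^2=n$ and a
time step $h>0$.  One step of the \emph{geodesic walk} $X_0,X_1,\dots$
from $x\in\MM^n$ is made as follows.
\begin{enumerate}
\item
Choose the direction of a point that is $\cH^n$-uniform in the unit
ball of the tangent cone~$T_x$.
\item
Follow a geodesic in that direction for a distance $\sqrt h\,\ell$,
using an independent copy of~$\ell$ and choosing uniformly among the
continuations at each seam point.
\end{enumerate}
When $x$ is not regular, or in the null set of cases where this rule
is not defined, use any measurable choice of geodesic with the given
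direction.  Points outside~$\MM^n$ are absorbing.  These conventions
do not affect the results.

The walk is \emph{unimodal} if the rotation-invariant vector of
length~$\ell$ in~$\RR^n$ has a radially nonincreasing density.  The
\emph{ball walk} instead jumps from~$x$ to a $\vol$-uniform point of
the ball of radius $\sqrt{(n+2)h}$ around~$x$.
\end{defn}

Gaussian steps, steps uniform in a ball, and steps of exponential
length are all unimodal.

\begin{theorem}[Invariance principle]\label{t:invariance}
There is a $\vol$-reversible Markov process $(B_t)_{t\geq0}$ with
continuous paths, defined from every starting point in~$\MM^n$, such
that
$$
  \bigl(X_{\lfloor t/h\rfloor}\bigr)_{t\geq0}
  \longrightarrow (B_t)_{t\geq0}
  \quad\text{in distribution as } h\to0
$$
in the Skorokhod topology, in both of the following cases.
\begin{enumerate}
\item\label{i:point}
$X$ is a unimodal geodesic walk started at any point of~$\MM^n$.
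\item\label{i:density}
$X$ is an arbitrary geodesic walk or the ball walk, started from any
law that has a density with respect to~$\vol$.
\end{enumerate}
The Dirichlet form of~$B$ is the Cheeger energy, namely the closure of
$\frac12\int|\nabla f|^2\,d\!\vol$ on compactly supported Lipschitz
functions.
\end{theorem}

The process $B$ is \emph{Brownian motion} on~$\MM$.  Its law when
started at~$z$ is written~$\bP_z$.

\begin{example}\label{e:wedge}
Glue two copies of~$\RR^n$ at a point~$z$.  From any other point,
Brownian motion stays in one copy forever.  From~$z$ it chooses each
copy with probability~$\frac12$.  Thus $\bP_z$ is not a continuous
function of~$z$, and the set~$\{z\}$, having capacity zero, is
invisible to the Dirichlet form.
\end{example}

\begin{remark}
Extendability of geodesics excludes boundaries.  Hence
Definition~\ref{d:space} does not cover every smoothly stratified
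space in the sense of \cite{MMT23}, although it requires neither
strata nor local exponential maps.  Convergence from individual
starting points is claimed only for unimodal geodesic walks.
\end{remark}

\subsection{Gaussians on tangent cones}

Let $\omega_n$ be the volume of the Euclidean unit ball.  The
\emph{density} $\theta(z)$ at $z\in\MM^n$ is the $\cH^n$-measure of
the unit ball in~$T_z$, divided by~$\omega_n$.  The \emph{Gaussian
measure} on~$T_z$ is the probability measure
$$
  \cN_z(dv)=\frac1{\theta(z)(2\pi)^{n/2}}\,e^{-|v|^2/2}\,\cH^n(dv).
$$

\begin{theorem}[Tangential CLT]\label{t:gaussian}
Fix any $z\in\MM^n$.  For a unimodal geodesic walk started at~$z$, the
law of $(kh)^{-1/2}\log_z X_k$ converges to~$\cN_z$ in total variation
whenever $k\to\infty$ and $kh\to0$.  Under~$\bP_z$, the law of
$t^{-1/2}\log_z B_t$ converges to~$\cN_z$ in total variation as
$t\to0$.
\end{theorem}

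The logarithms are defined with probability tending to~$1$.  The
measure~$\cN_z$ does not charge sets of lower dimension.  It therefore
differs in general from the limit laws for Fr\'echet means in
\cite{MMT23}, which can stick to lower strata.

\subsection{Heat dissipation}

The law of~$B_t$ under~$\bP_z$ has a density $p_t(z,\cdot\,)$ for all
$t>0$.  Write $\frac12\Delta$ for the generator of~$B$.

\begin{theorem}[Heat kernel]\label{t:heat}\mbox{}
\begin{enumerate}
\item\label{i:bound}
If $\MM$ is $\CAT(0)$, then for all $z\in\MM^n$, all $t>0$, and almost
all~$y$,
$$
  p_t(z,y)\leq\frac1{\theta(z)(2\pi t)^{n/2}}\,e^{-\dd(z,y)^2/2t}.
$$
Equality holds if $\MM$ is a cone with apex~$z$.
\item\label{i:weyl}
If $\MM$ is compact, then $-\Delta$ has discrete spectrum, and the
number of eigenvalues below~$\lambda$ is asymptotic to
$(2\pi)^{-n}\omega_n\vol(\MM)\lambda^{n/2}$ as $\lambda\to\infty$.
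\end{enumerate}
\end{theorem}

In particular $\cN_z$ is the heat kernel at time~$1$ from the apex
of~$T_z$.  It is thus infinitely divisible in the sense of being
embedded in a Markov semigroup.

\subsection{Martingales}

Without a linear structure, martingales are recognized by testing
against convex functions.

\begin{theorem}[Martingale property]\label{t:martingale}
Let $f$ be locally Lipschitz and convex along geodesics in an open set
$U\subseteq\MM$.  If $\tau$ is the exit time from an open set with
compact closure in~$U$, then $f(B_{t\wedge\tau})$ is a submartingale
under~$\bP_z$ for every $z\in\MM^n\cap U$.  Moreover, for every
$z\in\MM^n$ the Fr\'echet mean of~$\cN_z$ is the apex of~$T_z$.
\end{theorem}

\section{Geometric prerequisites}\label{s:prereqs}

\subsection{\texorpdfstring{$\CAT(\kappa)$}{CAT(k)} background}

After rescaling, assume $0\leq\kappa\leq\frac1{10}$.  Geodesics of
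length at most~$4$ are then the unique shortest paths between their
endpoints, and distance from a point is convex on the ball of
radius~$4$ around it.  Write $|v-v'|$ for distance in~$T_x$, write
$S_x$ for its unit sphere, and let $\pi_x(y)\in S_x$ be the direction
from~$x$ to~$y$.  Thus $\log_x y=\dd(x,y)\pi_x(y)$.

The following facts from \cite{BH99} are used freely: the first
variation formula, upper semicontinuity of angles in the three points
that define them, and the fact that two geodesics meeting at
angle~$\pi$ join to form a geodesic.

\begin{lemma}\label{l:hinge}
If $\dd(x,y)<2$ and $\dd(x,z)<2$, then
$$
  \dd(y,z)\geq e^{-\kappa\dd(x,y)^2}\,|\log_x y-\log_x z|.
$$
When $\kappa=0$ the restriction on distances is unnecessary.
\end{lemma}
\begin{proof}
For $\kappa=0$ this is hinge comparison.  Otherwise rescale to
$\kappa=1$, so that $a=\dd(x,z)$ and $b=\dd(x,y)$ are less
than~$\pi/4$.  Let $\alpha$ be the angle at~$x$, and set
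$s=\sin^2(\alpha/2)$ and $\Psi(u)=-\cos\sqrt u$.  The third sides
$\delta_0$ and~$\delta_1$ of the flat and spherical hinges satisfy
$$
  \delta_0^2=(1-s)(a-b)^2+s(a+b)^2,\qquad
  \Psi(\delta_1^2)=(1-s)\Psi\bigl((a-b)^2\bigr)+s\Psi\bigl((a+b)^2\bigr).
$$
On $[0,\pi^2/4]$ one has $\Psi'\geq1/\pi$ and $|\Psi''|\leq1/12$.
Hence
$\delta_0^2-\delta_1^2\leq\frac\pi6a^2b^2\sin^2\alpha
\leq\frac\pi6b^2\delta_0^2$, which gives
$\delta_1\geq e^{-b^2}\delta_0$.  Finally, $\dd(y,z)\geq\delta_1$ by
hinge comparison.
\end{proof}

\subsection{Blow-ups and singular sets}

A \emph{blow-up} of~$\MM$ is a pointed Gromov--Hausdorff limit of
spaces $(\MM,\dd/r_j,x_j)$, with $r_j\to0$ and $x_j$ in a bounded set.
Let $\MM^\circ$ be the open set of points that have a neighborhood
bi-Lipschitz to an open subset of~$\RR^n$.  Let $Z$ be the set of
points whose tangent cone has no factor~$\RR^{n-1}$.

The next statement collects results of Lytchak and Nagano
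\cite[Theorems~1.2--1.6]{LN19}, with the local and stability versions
from Sections~3--7, 11, and~12 of that paper.

\begin{thm}\label{t:LN}\mbox{}
\begin{enumerate}
\item\label{i:blowup}
Every sequence of rescalings as above has a convergent subsequence.
The limit is a proper, geodesically complete $\CAT(0)$ space of
dimension at most~$n$, and the rescaled volumes converge weakly to
$\cH^n$ on the limit.  If $x_j=z$ for all~$j$, then the limit
is~$T_z$.  More precisely, $\log_z$ maps $B(z,r)$ onto the ball of
radius~$r$ in~$T_z$ for $r\leq2$ and distorts distances on it
by~$o(r)$ as $r\to0$.
\item\label{i:top}
$\MM^n=\{z\mid\dim T_z=n\}$, and $\vol$ is finite on bounded sets.
\item\label{i:charts}
Near any regular point, some $n$ distance functions give a
bi-Lipschitz homeomorphism onto an open subset of~$\RR^n$.  If points
$y_j\in\MM$ converge, in a blow-up, to a point with tangent
cone~$\RR^n$, then $y_j\in\MM^\circ$ for large~$j$.
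\item\label{i:rectifiable}
The points whose tangent cone has no factor~$\RR^k$ form a countable
union of bi-Lipschitz images of compact subsets of~$\RR^{k-1}$.
\end{enumerate}
\end{thm}

Thus almost every point is regular.  Every point of
$\MM^n\setminus Z$ is a regular point or a seam point, because a
proper geodesically complete $\CAT(0)$ cone of dimension~$1$ consists
of finitely many rays, at least two.  Seam points lie
outside~$\MM^\circ$, since an open book with at least three pages does
not embed in~$\RR^n$.

\begin{lemma}\label{l:volume}
For $r\leq1$ and $z$ in a bounded set, $\vol B(z,r)\leq Cr^n$.  If
$z\in\MM^n$, then $\vol B(z,r)\geq e^{-n\kappa r^2}\omega_nr^n$, and
$\vol B(z,r)/(\omega_nr^n)\to\theta(z)$ as $r\to0$.
\end{lemma}
\begin{proof}
Contraction along geodesics toward~$z$ maps $B(z,1)$ onto $B(z,r)$ and
is $2r$-Lipschitz.  This gives the upper bound.  At regular points the
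lower bound follows from surjectivity of~$\log_z$ and
Lemma~\ref{l:hinge}, and regular points are dense in~$\MM^n$.  The
limit is Theorem~\ref{t:LN}.\ref{i:blowup}.
\end{proof}

\begin{lemma}\label{l:cone}
If $u\in S_z$ is a point at which $T_z$ has tangent cone~$\RR^n$, then
there is $\ve>0$ such that $y\in\MM^\circ$ whenever
$0<\dd(z,y)<\ve$ and $\angle(\pi_z(y),u)<\ve$.
\end{lemma}
\begin{proof}
Given a sequence of counterexamples~$y_j$, blow up at~$z$ with
$r_j=\dd(z,y_j)$ and apply Theorem~\ref{t:LN}.\ref{i:charts}.
\end{proof}

\begin{lemma}\label{l:lift}
Any continuous map from a closed disk to a blow-up of~$\MM$ is a
uniform limit of continuous maps to the rescaled spaces.
\end{lemma}
\begin{proof}
Triangulate the disk finely, approximate the images of the vertices,
and extend over the simplices inductively by coning along shortest
paths.  Convexity of small balls keeps the image of each simplex
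small.  Let the mesh tend to~$0$ slowly.
\end{proof}

\section{Geodesic steps}\label{s:steps}

This section shows that the rule in Definition~\ref{d:walk} is almost
surely defined and is reversible.  Up to a null set, $\MM$ is covered
by countably many bi-Lipschitz charts, so the area formula applies to
Lipschitz maps $\MM\to\RR^n$.  For regular~$x$, write $J_x$ for the
Jacobian of~$\log_x$.  Lemma~\ref{l:hinge} gives
$J_x\leq e^{n\kappa r^2}$ on $B(x,r)$ for $r\leq2$.

\subsection{Generic geodesics}

\begin{defn}
A geodesic is \emph{generic} if each of its points is either regular
or a seam point at which its directions lie off the spine.
\end{defn}

By Lemma~\ref{l:cone}, seam points are isolated along a generic
geodesic.

\begin{lemma}\label{l:generic}
Fix a regular point~$x$.  For almost every $v\in S_x$, the geodesics
of length~$\frac32$ with initial direction~$v$ are generic and finite
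in number.
\end{lemma}
\begin{proof}
The map $\pi=\pi_x$ is locally Lipschitz on $B(x,2)\setminus\{x\}$.
Discard three null sets of directions.

First, $\cH^{n-1}(Z)=0$ by Theorem~\ref{t:LN}.\ref{i:rectifiable}, so
$\pi(Z)$ is null.

Second, the directions with infinitely many geodesics of
length~$\frac32$ form a null set.  Indeed, for such a direction~$v$
the fiber of~$\log_x$ over~$tv$ is infinite for all
$t\in[\frac32,2)$, whereas almost all fibers are finite by the area
formula.

Third, consider the seam points~$z$ for which $\pi_z(x)$ lies in the
spine.  The claim is that their image under~$\pi$ is null.  The part
of the closed set $\MM\setminus\MM^\circ$ in $B(x,2)$ is a countable
union of sets $\psi(A)$, with $A\subset\RR^{n-1}$ compact and $\psi$
bi-Lipschitz.  Let $a$ be a density point of~$A$ at which
$\pi\circ\psi$ is differentiable, and suppose $z=\psi(a)$ is one of
the seam points under consideration.  Rescalings of~$\psi$ at~$a$ by
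some sequence $r_j\to0$ converge to a bi-Lipschitz map
$\psi_\infty:\RR^{n-1}\to T_z$ with $\psi_\infty(0)=0$.  Its image
lies in the spine by Theorem~\ref{t:LN}.\ref{i:charts}, and it fills
the spine by invariance of domain.  So $\pi_z(x)=\psi_\infty(e)$ for
some $e\neq0$.  Hence there are $a_j\in A$ with $(a_j-a)/r_j\to e$
such that $\psi(a_j)$ lies within~$o(r_j)$ of the segment~$[z,x]$.  As
$\pi$ is constant on that segment, the differential of $\pi\circ\psi$
at~$a$ annihilates~$e$.  The area formula proves the claim.

Let $\gamma$ start in one of the remaining directions.  If
$\gamma(s)\in\MM^n$, then $\gamma(s)$ is regular, or it is a seam
point at which the direction back to~$x$ is off the spine.  In the
latter case all antipodes of that direction are also off the spine.
In both cases Lemma~\ref{l:cone} gives
$\gamma(s')\in\MM^\circ\subseteq\MM^n$ for all $s'\neq s$ near~$s$.
The set of times spent in~$\MM^n$ is therefore open and closed.  So it
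contains all times, and $\gamma$ is generic.
\end{proof}

\begin{lemma}\label{l:germ}
Let $u\in S_z$, where $z$ is regular, or $z$ is a seam point and $u$
is off the spine.  If only finitely many geodesics of
length~$\frac12$ leave~$z$ in the direction~$u$, then they all agree
near~$z$.
\end{lemma}
\begin{proof}
Let $O$ be the open ball of radius~$\ve$ around~$u$ in~$S_z$, and set
$$
  W=\{y\mid 0<\dd(z,y)<\ve,\ \pi_z(y)\in O\}
  \quad\text{and}\quad
  A=W\cap\pi_z^{-1}(u).
$$
For small~$\ve$, the set $O$ is a spherical cap of dimension $n-1$,
the set $W$ is an $n$-manifold by Lemma~\ref{l:cone}, and $A$ is a
closed subset of~$W$ consisting of some number~$c$ of disjoint open
arcs.  The goal is $c\leq1$.  With coefficients in~$\ZZ/2$, Alexander
duality gives
$$
  H_{n-1}(W,W\setminus A)\cong H^1_c(A)\cong(\ZZ/2)^c,
$$
while $H_{n-1}(O,O\setminus u)\cong\ZZ/2$.  It suffices to show that
$\pi_z$ induces an injection from the first group to the second.

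Let $\alpha$ be a relative cycle whose image $\pi_z\alpha$ bounds.
Lemma~\ref{l:lift} provides a sequence $s\to0$ and continuous maps
$\iota_s:\overline O\to\MM$ such that $s^{-1}\log_z\iota_s$ tends
uniformly to the inclusion.  Slide each point~$y$ in the support
of~$\alpha$ along $[y,z]$ to distance~$s$ from~$z$.  It is then
within~$o(s)$ of $\iota_s\pi_z(y)$, and it can be moved there along a
shortest path.  During this homotopy its direction changes by~$o(1)$,
uniformly in~$y$.  By compactness of supports, for small~$s$ the
homotopy keeps $\alpha$ in~$W$ and keeps $\partial\alpha$ in
$W\setminus A$.  For the same reason, $\iota_s$ carries a relative
chain bounded by $\pi_z\alpha$ to a relative chain in
$(W,W\setminus A)$.  Thus $[\alpha]=[\iota_s\pi_z\alpha]=0$.
\end{proof}

\begin{prop}\label{p:generic}
Fix a regular point~$x$.  For almost every $v\in S_x$, the geodesics
of length~$1$ with initial direction~$v$ are generic and form a finite
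tree.  The tree branches exactly at seam points, with $k-1$
continuations at a seam point of valence~$k$.
\end{prop}
\begin{proof}
An incoming direction has one antipode at a regular point.  It has
$k-1$ antipodes at a seam point, if it is off the spine.  Each
antipode is the direction of a continuation, whose germ is unique by
Lemmas~\ref{l:generic} and~\ref{l:germ}.
\end{proof}

\begin{defn}
For $\dd(x,y)\leq1$, the \emph{weight} $w(x,y)$ is the product of
$1/(k-1)$ over the interior seam points of $[x,y]$ if that segment is
generic, and is~$0$ otherwise.  Write $P_\rho$ for the transition
kernel of a geodesic step whose velocity is uniform in the ball of
radius~$\rho$.
\end{defn}

The weight is symmetric in $x$ and~$y$.  It is the probability of
following $[x,y]$, given the initial velocity.  For regular~$x$ and
$\rho\leq1$, the area formula gives
\begin{equation}\label{eq:kernel}
  P_\rho(x,dy)=\frac{w(x,y)J_x(y)}{\omega_n\rho^n}\,
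  \mathbf1_{B(x,\rho)}(y)\vol(dy).
\end{equation}
If the tree up to length $\dd(x,y)$ has $N$ leaves, then
\begin{equation}\label{eq:weight}
  w(x,y)\geq2^{-N},
\end{equation}
because $N\geq1+\sum(k-2)$ and $k-1\leq2^{k-2}$.

\subsection{Reversibility}

\begin{lemma}\label{l:jacobian}
$J_x(y)=J_y(x)$ for almost all pairs with $\dd(x,y)<1$.
\end{lemma}
\begin{proof}
Use distance coordinates $a=\varphi(x)$ and $b=\psi(y)$ from
Theorem~\ref{t:LN}.\ref{i:charts} near two regular points.  At each
regular~$x$ in the first chart, the first variation formula and
compactness of~$S_x$ give a linear map $A_x:T_x\to\RR^n$ with
$$
  \varphi(x')-\varphi(x)=A_x\log_xx'+o\bigl(\dd(x,x')\bigr).
$$
Since $\varphi$ is bi-Lipschitz, $A_x$ and $A_x^{-1}$ are uniformly
bounded, and $\vol=|\det A_x|^{-1}da$ by \cite{Kir94}.  Define $A'_y$
in the same way for~$\psi$.

The function $\Phi(a,b)=\frac12\dd(x,y)^2$ is Lipschitz, and for
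regular~$x$ the first variation formula gives
$\nabla_a\Phi=-(A_x^{-1})^\top\log_xy$.  This is uniformly Lipschitz
in~$b$.  Hence the distributional derivative $\nabla_b\nabla_a\Phi$ is
a bounded function that agrees almost everywhere with the pointwise
derivative, and
$$
  J_x(y)=|\det A_x|\,|\det\nabla_b\nabla_a\Phi|\,|\det A'_y|.
$$
The same reasoning applies with $x$ and~$y$ exchanged, and
distributional derivatives commute.
\end{proof}

The maps $A_x$ trivialize the regular tangent spaces measurably.  Let
$\sigma$ be the measure on unit vectors at regular points whose
basepoint is distributed as~$\vol$ and whose direction is uniform.

\begin{prop}\label{p:reversible}
For $\sigma$-almost every~$\xi$, the uniform branching rule defines a
random geodesic ray with initial velocity~$\xi$.  Join independent
rays with velocities $\xi$ and~$-\xi$, and integrate against~$\sigma$.
The resulting measure~$\bQ$ on unit-speed geodesics $\RR\to\MM$ is
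invariant under shifts and reversal of time.  In particular, every
geodesic walk is $\vol$-reversible.
\end{prop}
\begin{proof}
For $t\leq1$, let $Q_t$ be the distribution of the random segment of
length~$t$ whose initial velocity is distributed as~$\sigma$.  Regard
segments as pairs of endpoints.  By~\eqref{eq:kernel},
$$
  \int_0^1Q_t\;n\omega_nt^{n-1}\,dt
  =w(x,y)J_x(y)\mathbf1_{\{\dd(x,y)<1\}}\vol(dx)\vol(dy).
$$
This is symmetric by Lemma~\ref{l:jacobian}.  So $Q_t$ is invariant
under reversal for almost all~$t$, and hence for all $t\leq1$ by weak
continuity in~$t$.  The terminal velocity of the segment is therefore
distributed as~$\sigma$, so the construction can be repeated to
produce a ray.  By the nature of the rule, the velocity of this ray is
a Markov process.

Fix $t\in(0,1]$.  Under~$\bQ$ the velocity $\eta=\gamma'(t)$ is
distributed as~$\sigma$.  Given~$\eta$, the future after time~$t$ is
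the random ray from~$\eta$, independently of the past.  By reversal
invariance of~$Q_t$, the reversed segment $\gamma|_{[0,t]}$ is the
random segment from~$-\eta$, and $\gamma|_{(-\infty,0]}$ continues it
by the same rule.  Thus $\gamma(t+\cdot\,)$ is distributed as~$\bQ$.
Reversal invariance of~$\bQ$ holds by construction.
\end{proof}

\section{Energy}\label{s:energy}

\subsection{Energy along geodesics}

Shifts act on $L^2(\bQ)$ as a strongly continuous unitary group, and
$f\mapsto f(\gamma(0))$ embeds $L^2=L^2(\vol)$ isometrically
in~$L^2(\bQ)$.  By the spectral theorem, each $f\in L^2$ has a finite
spectral measure~$\nu_f$ on~$\RR$ with
\begin{equation}\label{eq:spectral}
  \int\bigl(f(\gamma(t))-f(\gamma(0))\bigr)^2\,d\bQ
  =2\int(1-\cos t\lambda)\,\nu_f(d\lambda).
\end{equation}
For each bounded Borel function $\psi\geq0$, the map
$f\mapsto\int\psi\,d\nu_f$ is a bounded nonnegative quadratic form, so
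it is weakly lower semicontinuous.

\begin{defn}\label{d:energy}
The \emph{energy} of $f\in L^2$ is
$$
  \cE(f)=\frac n2\int\lambda^2\,\nu_f(d\lambda)
  =\frac n2\,\sup_{t>0}\frac1{t^2}
   \int\bigl(f(\gamma(t))-f(\gamma(0))\bigr)^2\,d\bQ.
$$
Let $\cW$ be the space of functions of finite energy, with squared
norm $\|f\|_2^2+\cE(f)$.
\end{defn}

The form $\cE$ is lower semicontinuous, so $\cW$ is a Hilbert space.
By definition,
\begin{equation}\label{eq:step-energy}
  \iint\bigl(f(x)-f(y)\bigr)^2P_\rho(x,dy)\vol(dx)\leq\rho^2\cE(f).
\end{equation}
The supremum in Definition~\ref{d:energy} is also the limit as
$t\to0$.  A function~$f$ in the space $\Lip_c$ of compactly supported
Lipschitz functions is differentiable almost everywhere, by
Rademacher's theorem in charts.  Dominated convergence therefore gives
$$
  \cE(f)=\frac12\int|\nabla f|^2\,d\!\vol
  \quad\text{for } f\in\Lip_c.
$$
The rest of this section shows that $\Lip_c$ is dense in~$\cW$.  In
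other words, a function that is regular along the geodesics seen
by~$\bQ$ cannot hide a jump in the singular set.

\subsection{Overlap}

\begin{defn}
A point $z$ is \emph{tame} if there are a neighborhood~$U$ of~$z$ and
constants $c,r_1>0$ such that the minimum of the measures
$P_{3r}(x,\cdot\,)$ and $P_{3r}(x',\cdot\,)$ has mass at least~$c$
whenever $x,x'\in U$ are regular and $\dd(x,x')\leq r<r_1$.
\end{defn}

The set of tame points is open.

\begin{prop}\label{p:overlap}
Every point outside~$Z$ is tame.
\end{prop}
\begin{proof}
Suppose $z\notin Z$ is not tame.  Then there are regular points
$x_j,x_j'\to z$ and radii $r_j\to0$, with $\dd(x_j,x_j')\leq r_j$, for
which the overlap tends to~$0$.  Pass to a blow-up $(Y,x)$ in which
$x_j'\to x'$.  Identify $T_{x_j}$ with~$\RR^n$.  By
Lemma~\ref{l:hinge}, along a subsequence the maps
$r_j^{-1}\log_{x_j}$ converge to a $1$-Lipschitz surjection
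$\LL:Y\to\RR^n$ with $|\LL(y)|=\dd(x,y)$.  Define $\LL'$ in the same
way from~$x_j'$.

\smallskip
\emph{Step 1: the blow-up splits.}  Let $e_1,\dots,e_{n-1}$ be an
orthonormal basis of a Euclidean factor of~$T_z$, and choose points
$p_i^\pm$ at distance~$1$ from~$z$ in the directions~$\pm e_i$.  As
$y\to z$, uniformly in $u\in S_y$,
\begin{equation}\label{eq:strained}
  \angle\bigl(u,\pi_y(p_i^+)\bigr)+\angle\bigl(u,\pi_y(p_i^-)\bigr)
  =\pi+o(1).
\end{equation}
For the upper bound, extend $u$ to a geodesic of length~$1$ and use
upper semicontinuity of angles; at~$z$ the sum is exactly~$\pi$ for
every direction.  The lower bound follows from the upper bound for an
antipode of~$u$.  Semicontinuity and~\eqref{eq:strained} also show
that the angles at~$y$ between $p_i^\pm$ and~$p_k^\pm$ tend to~$\pi/2$
for $i\neq k$.

Along a further subsequence, the functions
$\bigl(\dd(p_i^\pm,\cdot\,)-\dd(p_i^\pm,x_j)\bigr)/r_j$ converge to
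$1$-Lipschitz functions $b_i^\pm$ on~$Y$.  By~\eqref{eq:strained} and
the first variation formula, $b_i^++b_i^-=0$.  Set $b_i=b_i^-$.  From
any point of~$Y$, the limits of shortest paths toward $p_i^+$
and~$p_i^-$ form a line along which $b_i$ has slope~$1$ and the other
functions~$b_k$ are constant.  For fixed~$i$ these lines are mutually
parallel.  Repeated use of the product decomposition theorem
\cite[II.2.14]{BH99} gives
$$
  Y=\RR^{n-1}\times\cT,
$$
with $(b_1,\dots,b_{n-1})$ the first projection.  The factor~$\cT$ is
a proper, geodesically complete $\CAT(0)$ space of dimension at
most~$1$.  It is not a point, since $\LL$ is surjective.  So it is a
locally finite tree.

\smallskip
\emph{Step 2: the limit logarithms are folds.}  Choose the
identifications $T_{x_j}=\RR^n$ so that $\pi_{x_j}(p_i^\pm)$ tends to
$\pm$ the $i$th coordinate vector.  Convexity of distance and the
first variation formula at~$x_j$ give $b_i^\pm\geq\mp\LL_i$, where
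$\LL_i$ is the $i$th coordinate of~$\LL$.  Hence $\LL_i=b_i$ for
$i<n$.  Writing $x=(0,\tau_0)$, this means
$$
  \LL(a,\tau)=\bigl(a,\pm\dd(\tau,\tau_0)\bigr).
$$
A similar formula holds for~$\LL'$, with $x'=(a',\tau_0')$.  Choose an
open interval~$I$ in an edge of~$\cT$, close to~$\tau_0$ and
containing neither $\tau_0$ nor~$\tau_0'$.  Both $\LL$ and~$\LL'$ are
isometric on $\RR^{n-1}\times I$.  Fix a Euclidean ball~$D$ whose
closure lies in this set and in $B(x,1)$.  Write $|D|$ for its volume.

\smallskip
\emph{Step 3: both steps see most of the ball.}  Work in the rescaled
spaces, and let $D_j$ be balls converging to~$D$.  Then
$\vol D_j\to|D|$ by Theorem~\ref{t:LN}.\ref{i:blowup}.  By
Lemma~\ref{l:lift} and Brouwer degree, $\log_{x_j}(D_j)$ contains any
given compact subset of the open ball~$\LL(D)$ once $j$ is large.

The number of preimages of~$v$ under $\log_{x_j}$ has bounded integral
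over $\{|v|<3\}$, by the area formula and Lemma~\ref{l:volume}.  So
there is a constant~$N$ such that this number is at most~$N$ outside a
set of measure $|D|/10$.  Let $D_j^*\subseteq D_j$ be the set where
$w(x_j,\cdot\,)\geq2^{-N}$.  By~\eqref{eq:weight} and the area
formula,
$$
  \int_{D_j^*}J_{x_j}\,d\!\vol\geq\bigl(\tfrac9{10}-o(1)\bigr)|D|.
$$
Since $J_{x_j}\leq1+o(1)$, it follows that
$w(x_j,\cdot\,)J_{x_j}\geq2^{-N-1}$ on~$D_j$ outside a set of volume
at most $(\frac15+o(1))|D|$.  The same holds for~$x_j'$, after
enlarging~$N$.  By~\eqref{eq:kernel}, the two step distributions have
densities bounded below on a common set of volume at least $|D|/2$.
This contradicts the choice of $x_j$ and~$x_j'$.
\end{proof}

\subsection{Lipschitz approximation}

The last step of the next proof is the averaging argument familiar
from spaces with a Poincar\'e inequality \cite{FHK99}.

\begin{thm}\label{t:density}
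$\Lip_c$ is dense in~$\cW$.  Hence $\cE$ is the Cheeger energy.
\end{thm}
\begin{proof}
Let $\cW_0$ be the closure of~$\Lip_c$ in~$\cW$.  By weak compactness,
$\cW_0$ contains every $L^2$-limit of functions in~$\cW_0$ with
bounded energies.

Fix $f\in\cW$.  By Definition~\ref{d:energy}, truncation does not
increase energy, and multiplication by $1$-Lipschitz cutoffs with
values in $[0,1]$ keeps it bounded.  So assume that $f$ is bounded and
has compact support.

\smallskip
\emph{Removing the points that are not tame.}  Let $A\subseteq Z$ be
compact.  The claim is that there are functions $\chi\in\Lip_c$, with
values in~$[0,1]$ and equal to~$1$ near~$A$, of arbitrarily small norm
in~$\cW$.  Suppose first that $\cH^{n-2}(A)<\infty$.  Cover $A$ by
finitely many balls $B(a_i,s_i)$ with $s_i\leq\delta$ and
$\sum s_i^{n-2}\leq C$, where $C$ is independent of~$\delta$.  Set
$$
  \chi_\delta=\max_i\,\min\bigl\{1,(2-\dd(a_i,\cdot\,)/s_i)^+\bigr\}.
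$$
By Lemma~\ref{l:volume}, these functions have bounded energy and tend
to~$0$ in~$L^2$ as $\delta\to0$.  By Mazur's lemma, convex
combinations of them tend to~$0$ in~$\cW$.  In general, $A$ is covered
by countably many compact subsets of~$Z$ of finite
$\cH^{n-2}$-measure, by Theorem~\ref{t:LN}.\ref{i:rectifiable}.  Take
such functions for these sets with norms below $2^{-i}\ve$.  By
compactness a finite sum of them is at least~$1$ near~$A$.  Truncating
it at~$1$ proves the claim.

By Proposition~\ref{p:overlap}, the claim applies to the set~$A$ of
points in the support of~$f$ that are not tame.  Moreover
$$
  \cE\bigl((1-\chi)f\bigr)^{1/2}
  \leq\cE(f)^{1/2}+\|f\|_\infty\,\cE(\chi)^{1/2}.
$$
So assume further that the support of~$f$ consists of tame points.

\smallskip
\emph{Averaging.}  By compactness, the constants $c$ and~$r_1$ can be
chosen uniformly near the support.  For regular $x,x'$ there with
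$\dd(x,x')\leq r$, integrate
$(f(x)-f(x'))^2\leq2(f(x)-f(y))^2+2(f(x')-f(y))^2$ in~$y$ against the
minimum of the two step distributions.  Then integrate over $x$
and~$x'$.  Lemma~\ref{l:volume} and~\eqref{eq:step-energy} yield
\begin{equation}\label{eq:KS}
  \iint_{\dd(x,x')\leq r}\bigl(f(x)-f(x')\bigr)^2\vol(dx)\vol(dx')
  \leq Cr^{n+2}\cE(f)
\end{equation}
for all small~$r$.  For $x\in\MM^n$, let $f_r(x)$ be the average
of~$f$ with weight $(r-\dd(x,\cdot\,))^+$.  By Lemma~\ref{l:volume},
the total weight is comparable to~$r^{n+1}$ near the support.  So
$f_r$ is Lipschitz on~$\MM^n$ and extends to a function in~$\Lip_c$.
Subtracting the constant $f(x)$ and using Cauchy--Schwarz gives
$$
  \frac{|f_r(x)-f(x)|^2}{r^2}+|\nabla f_r(x)|^2
  \leq\frac C{r^{n+2}}\int_{B(x,r)}\bigl(f(x')-f(x)\bigr)^2\vol(dx')
$$
for almost every~$x$.  By~\eqref{eq:KS}, $f_r\to f$ in~$L^2$ with
bounded energies.  Thus $f\in\cW_0$.
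\end{proof}

Let $H_t=e^{t\Delta/2}$ be the semigroup on~$L^2$ associated
with~$\cE$.

\section{Convergence from diffuse initial laws}\label{s:diffuse}

The method of this section, which combines convergence of forms with
forward and backward martingales, is standard for reversible chains;
compare \cite{BC08}.

\subsection{Finite-dimensional distributions}

Quadratic forms $\cE_h$ on~$L^2$ \emph{Mosco converge} to~$\cE$ if
$\liminf\cE_h(f_h)\geq\cE(f)$ whenever $f_h\to f$ weakly, and every
$f$ is a strong limit of some~$f_h$ with $\cE_h(f_h)\to\cE(f)$.  This
implies strong convergence of resolvents \cite{Mos94}.  If
$\cE_h(f)=h^{-1}\<f,f-\Pi_hf\>$ for self-adjoint
contractions~$\Pi_h$, it follows that $\Pi_h^k\to H_t$ strongly
whenever $h\to0$ and $kh\to t$ \cite[Theorem~1.6.5]{EK86}.

\begin{prop}\label{p:fdd}
Let $X$ be a geodesic walk or the ball walk, with a bounded, compactly
supported initial density~$g$.  For $0<t_1<\dots<t_m$ and compactly
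supported continuous functions $f_1,\dots,f_m$,
$$
  \EE\prod_{i=1}^mf_i\bigl(X_{\lfloor t_i/h\rfloor}\bigr)
  \longrightarrow
  \bigl\<g,H_{t_1}\bigl(f_1H_{t_2-t_1}(f_2\cdots
  H_{t_m-t_{m-1}}f_m)\bigr)\bigr\>.
$$
\end{prop}
\begin{proof}
Let $\Pi_h$ be the transition operator of a geodesic walk.
By~\eqref{eq:spectral},
$$
  \cE_h(f)=\int\psi_h\,d\nu_f,
  \quad\text{where}\quad
  \psi_h(\lambda)=\frac{\EE\bigl[1-\cos(\sqrt h\,\ell\lambda)\bigr]}h.
$$
Here $0\leq\psi_h(\lambda)\leq n\lambda^2/2$, and
$\psi_h(\lambda)\to n\lambda^2/2$ locally uniformly.  Thus
$\cE_h(f)\to\cE(f)$ for every~$f$.  If $f_h\to f$ weakly, then for
every~$R$,
$$
  \liminf\cE_h(f_h)
  \geq\liminf\frac n2\int_{-R}^R\lambda^2\,d\nu_{f_h}
  \geq\frac n2\int_{-R}^R\lambda^2\,d\nu_f.
$$
Letting $R\to\infty$ proves Mosco convergence, and the claim follows.

For the ball walk, set $r=\sqrt{(n+2)h}$ and
$m_h(x)=\vol B(x,r)/(\omega_nr^n)$.  This walk is reversible with
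respect to $m_h\vol$, and its form is
$$
  \cE'_h(f)=\frac1{2h\omega_nr^n}\iint_{\dd(x,y)<r}
  \bigl(f(x)-f(y)\bigr)^2\vol(dx)\vol(dy).
$$
By Lemma~\ref{l:volume}, the functions $m_h$ are bounded below
on~$\MM^n$, are bounded above on bounded sets, and tend to~$1$ almost
everywhere.  By~\eqref{eq:kernel},
$\cE'_h\geq e^{-n\kappa r^2}\cE_h$, where $\cE_h$ is the form of the
geodesic walk with kernel~$P_r$.

At a regular point~$x$, the image of $\vol|_{B(x,r)}$ under~$\log_x$
dominates $1-o(1)$ times Lebesgue measure on the ball and has
asymptotically the same mass.  So dominated convergence gives
$\cE'_h(f)\to\cE(f)$ for $f\in\Lip_c$.  Consequently the forms
$f\mapsto\cE'_h(m_h^{-1/2}f)$ Mosco converge to~$\cE$.  The lower
bound comes from the geodesic walk, since multiplication by
$m_h^{-1/2}$ preserves weak limits.  The approximating sequence is
$m_h^{1/2}f$ for $f\in\Lip_c$, which suffices by
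Theorem~\ref{t:density}.  These are the forms of the transition
operators conjugated by~$m_h^{1/2}$.  Since $m_h^{-1/2}g\to g$ and
$m_h^{1/2}f_m\to f_m$ in~$L^2$, the claim follows again.
\end{proof}

\subsection{Tightness}

\begin{prop}\label{p:diffuse}
For every probability density~$g$, all geodesic walks and the ball
walk with initial density~$g$ converge in distribution to the same
law~$\bP_g$.  It is the law of a continuous Markov process with
semigroup~$H_t$.
\end{prop}
\begin{proof}
Approximating in total variation, assume that $g$ is bounded and
supported in $B(o,R)$.  By Proposition~\ref{p:fdd}, it suffices to
prove tightness with continuous limit points.  The argument is that of
Lyons and Zheng \cite{LZ88} and Takeda \cite{Tak89}.

Fix a time horizon~$T$.  As $\EE\ell^2<\infty$, there are $a_h\to0$
such that, with probability tending to~$1$, none of the first $T/h$
steps is longer than~$a_h$.  Fix $L>0$ and set $D=B(o,R+L+1)$.  Modify
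the walk so that it stays put instead of making a step that is longer
than~$a_h$ or ends outside~$D$.  With probability tending to~$1$, this
changes nothing until time~$T$ or the exit from $B(o,R+L)$.  The
modified kernel~$\Pi$ is reversible with respect to the restriction
to~$D$ of $\vol$ or $m_h\vol$.  The mass of this restriction tends
to~$\vol D$, and the initial law is at most $2\|g\|_\infty$ times it.

For a $1$-Lipschitz function~$f$ and $j<k$,
\begin{align*}
  (f+\Pi f)(X_k)-(f+\Pi f)(X_j)
  &=\sum_{i=j}^{k-1}\bigl(f(X_{i+1})-\Pi f(X_i)\bigr)\\
  &\quad-\sum_{i=j}^{k-1}\bigl(f(X_i)-\Pi f(X_{i+1})\bigr).
\end{align*}
For the stationary chain, the terms of the first sum are martingale
differences, and those of the second are martingale differences in
reversed time.  They are bounded by~$2a_h$ and have conditional
variance at most $(n+2)h$.  Also $|\Pi f-f|\leq a_h$.  Freedman's
maximal inequality \cite{Fre75} therefore gives, for the modified walk
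started from~$g$ and any time interval of length~$t$,
$$
  \limsup_{h\to0}\bP\bigl(f(X)\text{ oscillates by at least } s
  \text{ on the interval}\bigr)
  \leq C\|g\|_\infty\vol(D)\,e^{-cs^2/t},
$$
where $C$ and $c>0$ depend only on~$n$.

Take $f=\dd(o,\cdot\,)$, $s=L$, and $t=T$.  By~\eqref{eq:growth}, the
limiting probability of leaving $B(o,R+L)$ by time~$T$ tends to~$0$ as
$L\to\infty$.  Next fix~$L$, let $f$ run over the distance functions
from a finite $s$-net in~$D$, and sum over $\lceil T/t\rceil$
intervals.  The resulting bound tends to~$0$ as $t\to0$, which
controls the modulus of continuity.
\end{proof}

\section{Gaussian domination}\label{s:domination}

Fix $z\in\MM^n$ and a unimodal geodesic walk started at~$z$.  A
radially nonincreasing function on~$\RR^n$ is a mixture of indicator
functions of balls.  Hence the walk can be generated by first choosing
independent, identically distributed radii $\rho_1,\rho_2,\dots$ with
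$\EE\rho_i^2=(n+2)h$, and then using the kernel $P_{\rho_i}$ at
step~$i$.  Radial functions on~$\RR^n$ are also regarded as functions
of the radius.

\subsection{Comparison with a Euclidean walk}

Condition on the radii.  Let $\upsilon_\rho$ be the uniform
probability density on the ball of radius~$\rho$ in~$\RR^n$.  Set
$\beta_i=e^{-\kappa\rho_i^2}$, and define
$$
  F_1=\beta_1^{-n}\upsilon_{\rho_1}
  \quad\text{and}\quad
  F_{i+1}=F_i(\beta_{i+1}\,\cdot\,)*\upsilon_{\rho_{i+1}}.
$$
Each $F_i$ is radially nonincreasing, because the volume of the
intersection of two balls decreases with the distance between their
centers.  Its integral is $(\beta_1\cdots\beta_i)^{-n}$.

\begin{lemma}\label{l:domination}
Let $D=B(z,r)$ with $r\leq1$, and assume $\rho_1,\dots,\rho_k\leq1$.
For $1\leq i\leq k$, the law of~$X_i$ on the event
$\{X_1,\dots,X_i\in D\}$ has a density
$$
  q_i\leq\theta(z)^{-1}F_i\bigl(\dd(z,\cdot\,)\bigr).
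$$
If $\kappa=0$, this holds with $D=\MM$ and with arbitrary radii.
\end{lemma}
\begin{proof}
The vector $\log_zX_1$ is uniform on a ball in~$T_z$ of measure
$\theta(z)\omega_n\rho_1^n$.  If $X_1$ lies in a set
$A\subseteq B(z,\rho_1)$, then this vector lies in $\log_zA$, whose
measure is at most $\beta_1^{-n}\vol A$ by Lemma~\ref{l:hinge}.  This
proves the case $i=1$, whichever geodesic is chosen in the first step.

Reversibility gives $q_{i+1}=\mathbf1_DP_{\rho_{i+1}}q_i$.  Let
$x\in D$ be regular, and let $y$ be the endpoint of a step from~$x$
with velocity~$v$.  Then $\dd(z,y)\geq\beta_{i+1}|\log_xz-v|$ by
Lemma~\ref{l:hinge}.  Since $F_i$ is nonincreasing,
\begin{align*}
  \theta(z)\,q_{i+1}(x)
  &\leq\int_{\RR^n}F_i\bigl(\beta_{i+1}|\log_xz-v|\bigr)\,
    \upsilon_{\rho_{i+1}}(v)\,dv\\
  &=F_{i+1}\bigl(\dd(z,x)\bigr)
\end{align*}
for almost every $x\in D$.
\end{proof}

\begin{lemma}\label{l:mass}
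Let $\Theta_j\geq0$ be radially nonincreasing functions on~$\RR^n$
whose integrals tend to~$1$ and whose mass concentrates at the origin.
Then for every $r\in(0,1]$,
$$
  \int_{B(z,r)}\Theta_j\bigl(\dd(z,y)\bigr)\vol(dy)\to\theta(z).
$$
\end{lemma}
\begin{proof}
Write $\Theta_j$ as a mixture of the densities~$\upsilon_a$.  The
mixing measures tend to the unit mass at $a=0$.  For~$\upsilon_a$ the
integral is $\vol B(z,\min\{a,r\})/(\omega_na^n)$.  By
Lemma~\ref{l:volume}, this is bounded and tends to~$\theta(z)$ as
$a\to0$.
\end{proof}

\subsection{Leaving a singular point}

Set
$$
  g_t^z=\theta(z)^{-1}G_t\bigl(\dd(z,\cdot\,)\bigr)\mathbf1_{B(z,1)}.
$$
By Lemma~\ref{l:mass}, its integral tends to~$1$ as $t\to0$.

\begin{prop}\label{p:entrance}
Let $k\to\infty$ and $t=kh\to0$.  For every $r>0$, the probability
that the walk leaves $B(z,r)$ within $k$ steps tends to~$0$.  The
total variation distance between the law of~$X_k$ and $g_t^z\vol$ also
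tends to~$0$.
\end{prop}
\begin{proof}
By the law of large numbers,
$$
  \frac1t\sum_{i\leq k}\rho_i^2\to n+2
  \quad\text{and}\quad
  \frac1t\max_{i\leq k}\rho_i^2\to0
$$
in probability.  It is enough to treat deterministic radii with these
properties.  Assume $r\leq1$, and use the notation of
Lemma~\ref{l:domination}.

\smallskip
\emph{The upper bound has mass close to~$1$.}  The product
$\beta_1\cdots\beta_k$ tends to~$1$.  Up to a factor tending to~$1$,
the function $F_k$ is the density of $\sum c_iV_i$, where the $V_i$
are independent with densities~$\upsilon_{\rho_i}$ and $c_i\to1$
uniformly.  By Lindeberg's theorem, $t^{n/2}F_k(\sqrt t\,\cdot\,)$
converges weakly to~$G_1$.  Radial monotonicity upgrades this to
pointwise convergence away from~$0$, and Scheff\'e's lemma upgrades it
to convergence in $L^1(\RR^n)$.  Apply Lemma~\ref{l:mass} to
$\max\{F_k,G_t\}$, to $\min\{F_k,G_t\}$, and to~$G_t$.  The result is
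\begin{equation}\label{eq:upper}
  \bigl\|\theta(z)^{-1}F_k(\dd(z,\cdot\,))\mathbf1_D-g_t^z\bigr\|_1\to0.
\end{equation}

\smallskip
\emph{Little mass escapes.}  Let $\chi=\eta(\dd(z,\cdot\,))$, where
$\eta$ is smooth and nonincreasing, equals~$1$ on $[0,r/2]$, and
vanishes on $[r,\infty)$.  Constants below may depend on $z$ and~$r$.
Distance from~$z$ is convex, so the second derivative of~$\chi$ along
any unit-speed geodesic is bounded above by a constant.  At a regular
point, steps with opposite velocities join to form a geodesic.
Pairing them gives $P_\rho\chi-\chi\leq C\rho^2$ almost everywhere.

For $\rho<r/4$, the function $P_\rho\chi-\chi$ vanishes on $B(z,r/4)$
and outside $B(z,2)$.  By reversibility its integral is~$0$.  The
one-sided bound therefore implies
$$
  \|P_\rho\chi-\chi\|_1\leq C\rho^2.
$$
Outside $B(z,r/4)$ the densities $q_i$ are uniformly bounded, because
monotonicity gives $F_i(r/4)\,\omega_n(r/4)^n\leq\int F_i\leq2$.
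Since $\chi$ vanishes outside~$D$,
$$
  \int q_{i+1}\chi\,d\!\vol
  =\int q_i\,P_{\rho_{i+1}}\chi\,d\!\vol
  \geq\int q_i\chi\,d\!\vol-C\rho_{i+1}^2.
$$
Also $\int q_1\chi\,d\!\vol=1$.  Hence
$\int q_k\,d\!\vol\geq1-C\sum\rho_i^2\to1$, which is the first
assertion.

Finally, $q_k$ lies below $\theta(z)^{-1}F_k(\dd(z,\cdot\,))\mathbf1_D$,
and both functions have integral tending to~$1$.  So their difference
tends to~$0$ in~$L^1$, and~\eqref{eq:upper} gives the second
assertion.
\end{proof}

\section{Geometric central limit theorems}\label{s:CLT}

\subsection{The invariance principle}

\begin{proof}[Proof of Theorem~\ref{t:invariance}]
Fix $z\in\MM^n$, a unimodal geodesic walk from~$z$, and $r>0$.  Let
$\hat g_t$ be $g_t^z$ normalized to have integral~$1$.  By
Proposition~\ref{p:entrance} and a diagonal argument, there is a
function $\ve(t)$, tending to~$0$ as $t\to0$, with the following
property.  For fixed~$t$ and all sufficiently small~$h$, setting
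$k=\lfloor t/h\rfloor$,
\begin{itemize}
\item
the walk leaves $B(z,r)$ within $k$ steps with probability at
most~$\ve(t)$, and
\item
the law of~$X_k$ is within $\ve(t)$ of $\hat g_t\vol$ in total
variation.
\end{itemize}
Consider the process that rests at~$z$ until time~$kh$ and then
follows the walk with initial density~$\hat g_t$.  It can be coupled
with the original walk so that the two stay within distance~$r$ for
all time, except with probability $2\ve(t)$.  By
Proposition~\ref{p:diffuse}, it converges as $h\to0$ to a limit that
does not depend on the step length.

Since $r$ and~$t$ can be taken arbitrarily small, the laws of the
original walks are Cauchy in the Prokhorov metric.  They therefore
converge to a law~$\bP_z$ that does not depend on the step length.
This law is carried by continuous paths, because the largest step in
any bounded time interval tends to~$0$ in probability.  Being a limit
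of measurable kernels, $\bP_z$ is measurable in~$z$.

Total variation distance is lower semicontinuous under weak
convergence, so
\begin{equation}\label{eq:entrance}
  \bigl\|\bP_z\bigl(B_{t+\cdot}\in\cdot\,\bigr)-\bP_{\hat g_t}\bigr\|_{TV}
  \leq\ve(t).
\end{equation}
Letting $t\to0$ shows that $B_s$ has a density under~$\bP_z$ for every
$s>0$.  In particular the paths stay in the closed set~$\MM^n$.

Dominated convergence gives $\bP_g=\int\bP_z\,g(z)\vol(dz)$ for every
probability density~$g$.  Hence $\EE_zf(B_t)=H_tf(z)$ for almost
all~$z$, and $\bP_g$ is Markov with transition laws~$\bP_z$.  The
Markov property under~$\bP_z$ is a family of identities between
expectations of bounded functionals that involve only times bounded
away from~$0$.  The corresponding identities hold
under~$\bP_{\hat g_t}$, so they pass to~$\bP_z$
by~\eqref{eq:entrance}.

This proves part~\ref{i:point}.  Part~\ref{i:density} is
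Proposition~\ref{p:diffuse}.  Reversibility is symmetry of~$H_t$, and
the Dirichlet form is identified by Theorem~\ref{t:density}.
\end{proof}

\subsection{The tangential CLT}

\begin{proof}[Proof of Theorem~\ref{t:gaussian}]
By Proposition~\ref{p:entrance} and~\eqref{eq:entrance}, it suffices
to treat a point with density~$\hat g_t$.  Set $s=t^{1/4}$.  The map
$\log_z$ sends $B(z,s)$ onto the ball of radius~$s$ in~$T_z$ and is
$e^{\kappa s^2}$-Lipschitz there.  So the image of~$\vol$ dominates
$e^{-n\kappa s^2}\cH^n$ on that ball.  As $\log_z$ preserves distance
from~$z$, the image of $\hat g_t\vol$ under $t^{-1/2}\log_z$ dominates
$(1-o(1))\,\cN_z$ on the ball of radius~$t^{-1/4}$.  Both measures
have total mass~$1$, and the $\cN_z$-measure of this ball tends
to~$1$.  Convergence in total variation follows.
\end{proof}

\subsection{Heat kernel bounds and Weyl's law}

\begin{proof}[Proof of Theorem~\ref{t:heat}]
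Suppose $\kappa=0$, and use Gaussian steps.  Then
$F_k=\upsilon_{\rho_1}*\dots*\upsilon_{\rho_k}$, whose average over
the radii is~$G_{kh}$.  By Lemma~\ref{l:domination} with $D=\MM$,
\begin{equation}\label{eq:walk-bound}
  \bP(X_k\in dy)\leq\theta(z)^{-1}G_{kh}\bigl(\dd(z,y)\bigr)\vol(dy).
\end{equation}
The inequality persists in the weak limit.  On a cone with apex~$z$
both sides have mass~$1$, so they are equal.  This proves
part~\ref{i:bound}.

For part~\ref{i:weyl}, equation~\eqref{eq:kernel} gives
$\|P_\rho f\|_2\leq C\rho^{-n/2}\|f\|_1$ for $\rho\leq1$,
and~\eqref{eq:step-energy} gives
$\|f-P_\rho f\|_2\leq\rho\,\cE(f)^{1/2}$.  Optimizing over~$\rho$
yields the Nash inequality
$$
  \|f\|_2^{2+4/n}\leq C\bigl(\cE(f)+\|f\|_2^2\bigr)\|f\|_1^{4/n}.
$$
By \cite[Theorem~2.1]{CKS87}, it follows that $p_t\leq Ct^{-n/2}$
almost everywhere for $t\leq1$.  Since $\vol(\MM)$ is finite, $H_t$ is
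Hilbert--Schmidt.  So the eigenvalues $\lambda_j$ of~$-\Delta$ are
discrete, and
$$
  \sum_je^{-t\lambda_j}=\iint p_t(z,y)^2\vol(dy)\vol(dz).
$$

Let $t\to0$ along any sequence.  For almost every~$z$, both
$p_t(z,\cdot\,)$ and~$g_t^z$ are $O(t^{-n/2})$, and their
$L^1$-distance tends to~$0$ by~\eqref{eq:entrance}.  Also
$G_t^2=(4\pi t)^{-n/2}G_{t/2}$, and $\theta(z)=1$ almost everywhere.
Lemma~\ref{l:mass} then gives
$$
  (4\pi t)^{n/2}\int p_t(z,y)^2\vol(dy)\to1
$$
for almost every~$z$.  These quantities are uniformly bounded, so
$\sum_je^{-t\lambda_j}\sim(4\pi t)^{-n/2}\vol(\MM)$.  Karamata's
Tauberian theorem completes the proof.
\end{proof}

\subsection{The martingale property}

\begin{proof}[Proof of Theorem~\ref{t:martingale}]
Use the walk with kernel~$P_\rho$, where $\rho=\sqrt{(n+2)h}$.  If $x$
is regular and $B(x,\rho)\subseteq U$, then pairing opposite
velocities gives $P_\rho f(x)\geq f(x)$.  After its first step the
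walk almost surely visits only regular points, and the first step
changes~$f$ by~$O(\rho)$.

The sets $U_a=\{x\in B(o,1/a)\mid\dd(x,\MM\setminus U)>a\}$
exhaust~$U$ as $a\to0$.  For small~$h$, the process $f(X_k)$, $k\geq1$,
stopped on leaving~$U_a$, is a uniformly bounded submartingale.  For
all but countably many~$a$, the exit time from~$U_a$ is a
$\bP_z$-almost surely continuous function of the path, on any bounded
time interval.  For those~$a$ the submartingale property passes to the
limit in Theorem~\ref{t:invariance}.  Optional stopping gives the
statement for~$\tau$.

For the last assertion, work on the cone~$T_z$, which satisfies
Definition~\ref{d:space} with $\kappa=0$.  For $u\in T_z$, the
function $f=-\<\,\cdot\,,u\>$ is a nonnegative multiple of a Busemann
function, so it is convex and Lipschitz.  For the walk from the apex
with Gaussian steps, pairing gives
$\EE f(X_k)\geq\EE f(X_1)=O(\sqrt h)$.  Take $k=\lfloor1/h\rfloor$.
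The bound~\eqref{eq:walk-bound} provides uniform integrability, so
$\int\<v,u\>\,\cN_z(dv)\leq0$ in the limit.  Therefore
$$
  \int|v-u|^2\,\cN_z(dv)\geq\int|v|^2\,\cN_z(dv)+|u|^2,
$$
and the Fr\'echet function of~$\cN_z$ is minimized exactly at the
apex.
\end{proof}

\begin{thebibliography}{DGPS21}

\bibitem[BB95]{BB95}
Werner Ballmann and Michael Brin,
\emph{Orbihedra of nonpositive curvature},
Publ. Math. IH\'ES \textbf{82} (1995), 169--209.

\bibitem[BC08]{BC08}
Krzysztof Burdzy and Zhen-Qing Chen,
\emph{Discrete approximations to reflected Brownian motion},
Ann. Probab. \textbf{36} (2008), 698--727.

\bibitem[BH99]{BH99}
Martin Bridson and Andr\'e Haefliger,
\emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BHV01]{BHV01}
Louis Billera, Susan Holmes, and Karen Vogtmann,
\emph{Geometry of the space of phylogenetic trees},
Adv. in Appl. Math. \textbf{27} (2001), 733--767.

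\bibitem[BK01]{BK01}
Michael Brin and Yuri Kifer,
\emph{Brownian motion, harmonic functions and hyperbolicity for
Euclidean complexes}, Math. Z. \textbf{237} (2001), 421--468.

\bibitem[Bou05]{Bou05}
Taoufik Bouziane,
\emph{Brownian motion in Riemannian admissible complexes},
Illinois J. Math. \textbf{49} (2005), 559--580.

\bibitem[CCI26]{CCI26}
Emanuele Caputo, Nicola Cavallucci, and Toni Ikonen,
\emph{Sobolev-to-Lipschitz property of geodesically complete spaces
with curvature bounded from above}, preprint, 2026.
\textsf{arXiv:2606.24374}

\bibitem[Che99]{Che99}
Jeff Cheeger,
\emph{Differentiability of Lipschitz functions on metric measure
spaces}, Geom. Funct. Anal. \textbf{9} (1999), 428--517.

\bibitem[CKS87]{CKS87}
Eric Carlen, Shigeo Kusuoka, and Daniel Stroock,
\emph{Upper bounds for symmetric Markov transition functions},
Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{23} (1987), 245--287.

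\bibitem[CLY84]{CLY84}
Shiu-Yuen Cheng, Peter Li, and Shing-Tung Yau,
\emph{Heat equations on minimal submanifolds and their applications},
Amer. J. Math. \textbf{106} (1984), 1033--1065.

\bibitem[DGM76]{DGM76}
Am\'ed\'ee Debiard, Bernard Gaveau, and Edmond Mazet,
\emph{Th\'eor\`emes de comparaison en g\'eom\'etrie riemannienne},
Publ. Res. Inst. Math. Sci. \textbf{12} (1976), 391--425.

\bibitem[DGPS21]{DGPS21}
Simone Di Marino, Nicola Gigli, Enrico Pasqualetto, and Elefterios
Soultanis,
\emph{Infinitesimal Hilbertianity of locally $\CAT(\kappa)$-spaces},
J. Geom. Anal. \textbf{31} (2021), 7621--7685.

\bibitem[EK86]{EK86}
Stewart Ethier and Thomas Kurtz,
\emph{Markov processes: characterization and convergence}, Wiley, 1986.

\bibitem[EnK01]{EnK01}
Nathana\"el Enriquez and Yuri Kifer,
\emph{Markov chains on graphs and Brownian motion},
J. Theoret. Probab. \textbf{14} (2001), 495--510.

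\bibitem[FHK99]{FHK99}
Bruno Franchi, Piotr Haj{\l}asz, and Pekka Koskela,
\emph{Definitions of Sobolev classes on metric spaces},
Ann. Inst. Fourier \textbf{49} (1999), 1903--1924.

\bibitem[Fre75]{Fre75}
David Freedman,
\emph{On tail probabilities for martingales},
Ann. Probab. \textbf{3} (1975), 100--118.

\bibitem[J{\o}r75]{Jor75}
Erik J{\o}rgensen,
\emph{The central limit problem for geodesic random walks},
Z. Wahrsch. Verw. Gebiete \textbf{32} (1975), 1--64.

\bibitem[Kir94]{Kir94}
Bernd Kirchheim,
\emph{Rectifiable metric spaces: local structure and regularity of the
Hausdorff measure}, Proc. Amer. Math. Soc. \textbf{121} (1994),
113--123.

\bibitem[KLP21]{KLP21}
Vitali Kapovitch, Alexander Lytchak, and Anton Petrunin,
\emph{Metric-measure boundary and geodesic flow on Alexandrov spaces},
J. Eur. Math. Soc. \textbf{23} (2021), 29--62.

\bibitem[KMS01]{KMS01}
Kazuhiro Kuwae, Yoshiroh Machigashira, and Takashi Shioya,
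\emph{Sobolev spaces, Laplacian, and heat kernel on Alexandrov spaces},
Math. Z. \textbf{238} (2001), 269--316.

\bibitem[Kra11]{Kra11}
Linus Kramer,
\emph{On the local structure and the homology of $\CAT(\kappa)$ spaces
and Euclidean buildings}, Adv. Geom. \textbf{11} (2011), 347--369.

\bibitem[LN19]{LN19}
Alexander Lytchak and Koichi Nagano,
\emph{Geodesically complete spaces with an upper curvature bound},
Geom. Funct. Anal. \textbf{29} (2019), 295--342.
\textsf{arXiv:1804.05189}

\bibitem[LZ88]{LZ88}
Terence Lyons and Weian Zheng,
\emph{A crossing estimate for the canonical process on a Dirichlet
space and a tightness result}, Ast\'erisque \textbf{157--158} (1988),
249--271.

\bibitem[MMT23]{MMT23}
Jonathan Mattingly, Ezra Miller, and Do Tran,
\emph{Central limit theorems for Fr\'echet means on stratified spaces},
preprint, 2023. \textsf{arXiv:2311.09455}

\bibitem[Mos94]{Mos94}
Umberto Mosco,
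\emph{Composite media and asymptotic Dirichlet forms},
J. Funct. Anal. \textbf{123} (1994), 368--421.

\bibitem[Nye20]{Nye20}
Tom Nye,
\emph{Random walks and Brownian motion on cubical complexes},
Stochastic Process. Appl. \textbf{130} (2020), 2185--2199.

\bibitem[Pin76]{Pin76}
Mark Pinsky,
\emph{Isotropic transport process on a Riemannian manifold},
Trans. Amer. Math. Soc. \textbf{218} (1976), 353--360.

\bibitem[Tak89]{Tak89}
Masayoshi Takeda,
\emph{On a martingale method for symmetric diffusion processes and its
applications}, Osaka J. Math. \textbf{26} (1989), 605--623.

\bibitem[Thu96]{Thu96}
Paul Thurston,
\emph{$\CAT(0)$ $4$-manifolds possessing a single tame point are
Euclidean}, J. Geom. Anal. \textbf{6} (1996), 475--494.

\bibitem[WN25]{WN25}
William Woodman and Tom Nye,
\emph{Brownian motion, bridges and Bayesian inference in phylogenetic
tree space}, preprint, 2025. \textsf{arXiv:2506.22135}

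\end{thebibliography}
\end{document}
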